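\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}

\title{Two spectra determine a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

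\begin{document}

\begin{abstract}
Let $G$ be the random graph $G(n,p)$, where $d=np(1-p)\ge(\log n)^{10}$ and $n$ is large. We prove that, with probability at least
\[
 1-\exp(-d^{1/9}/2),
\]
for every vertex $v$ the adjacency spectra of $G$ and $G-v$ determine $G$ up to isomorphism. The numbers of closed walks at $v$ of lengths less than $2n$ already suffice. They identify the adjacency matrix, up to a signed permutation, among all symmetric integer matrices of order $n$. For closed walks, the range of $p$ is optimal up to the power of the logarithm. This settles the two-spectra version of Haemers' conjecture, for sparse as well as dense random graphs. The closest earlier result, due to Xiang, concerns the spectra of $G(n,1/2)$ and its complement. Our proof extends the common subspace comparison of Liang, Yu, and Yu from column spaces to invariant subgroups of $\Z^n$.
\end{abstract}

\maketitle

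\section{Introduction}

We ask how much of a random graph can be recovered from the spectral data at one vertex. Our main result says that the whole graph can be recovered, from any vertex, once the graph and its complement have polylogarithmic average degree.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large, and let $p\in(0,1)$ satisfy $d=np(1-p)\ge(\log n)^{10}$. Let $A$ be a symmetric $n\times n$ matrix with independent Bernoulli$(p)$ entries above the diagonal and with fixed diagonal entries in $\{0,1\}$. With probability at least $1-\exp(-d^{1/9}/2)$, the following holds. Whenever $A'$ is a symmetric $n\times n$ integer matrix and $i,i'\in[n]$ satisfy
\begin{equation}\label{eq:walks}
 (A^j)_{ii}=((A')^j)_{i'i'},\qquad 1\le j\le2n-1,
\end{equation}
there is a signed permutation matrix $S$ with $A'=S^TAS$ and $Se_{i'}=e_i$.
\end{theorem}

For an adjacency matrix, $(A^j)_{ii}$ counts closed walks of length $j$ at the vertex $i$. The problem of determining a graph from walk counts at a single vertex was studied by Fuhlbr\"uck, K\"obler, Verbitsky, and Zhukovskii in~\cite{FKVZ}. Their positive result assumes that the graph is determined by its spectrum and has an irreducible characteristic polynomial. For almost all graphs it is therefore conditional on Haemers' conjecture, recalled below. For closed walks, Theorem~\ref{thm:main} gives an unconditional answer.

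\begin{corollary}\label{cor:graphs}
Let $n,p,d$ be as in Theorem~\ref{thm:main}, and let $G=G(n,p)$. With probability at least $1-\exp(-d^{1/9}/2)$, the following holds for every vertex $v$ of $G$. If a graph $G'$ is cospectral with $G$, and $G'-v'$ is cospectral with $G-v$, then some isomorphism from $G'$ to $G$ takes $v'$ to $v$.
\end{corollary}

\begin{proof}
By Cramer's rule, the ratio of the characteristic polynomials of $G-v$ and $G$ is $\sum_{j\ge0}(A^j)_{vv}t^{-j-1}$. So the adjacency matrices satisfy~\eqref{eq:walks}. Taking absolute values of the entries in $A'=S^TAS$ removes the signs.
\end{proof}

It was proved by Xiang in~\cite{Xiang} that, with probability tending to one, $G(n,1/2)$ is determined by its \emph{generalized spectrum}, that is, by its spectrum together with that of its complement. That proof uses Seidel switching, a symmetry which is special to $p=1/2$. Corollary~\ref{cor:graphs} concerns a different pair of spectra, and to our knowledge it is new for every $p$. We know of no earlier theorem determining $G(n,p)$ from a bounded number of adjacency spectra for any fixed $p\ne1/2$, or anywhere in the sparse range above.

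\begin{remark*}
If $np\le(1-\varepsilon)\log n$, then $G(n,p)$ has an isolated vertex with probability tending to one, and the closed walks at that vertex say nothing about the rest of the graph. Thus the exponent $10$ in Theorem~\ref{thm:main} cannot be lowered below $1$. We have not optimized the exponents $10$ and $1/9$.
\end{remark*}

\subsection{Background}

A Jacobi matrix is determined by its spectrum and the spectrum obtained after deleting its first row and column; see Hochstadt~\cite{Hochstadt}. A general real symmetric matrix has far too many parameters for this, so any such result for graphs must use integrality.

Haemers' conjecture~\cite{vDH,Haemers} states that almost all graphs are determined by one spectrum. It remains open, and we do not prove it. The analogous statement for trees was disproved by Schwenk in~\cite{Schwenk}. Exponentially many graphs determined by their spectrum were constructed by Koval and Kwan in~\cite{KK}.

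The arithmetic approach to the generalized spectrum, through rational orthogonal matrices, was introduced by Wang and Xu in~\cite{WX}; see also Wang~\cite{Wang}. It applies to almost all graphs by the controllability theorem of O'Rourke and Touri~\cite{OT}. For $G(n,p)$ with fixed $p$, orthogonal matrices with a fixed denominator were excluded by Wang and Zhao in~\cite{WZ}; see also Zhao~\cite{Zhao}. The theorem of Xiang treats all denominators for the generalized spectrum when $p=1/2$.

Deleting the row and column $i$ of $A$ leaves a symmetric matrix $B$, and the deleted column gives a vector $b$. Our problem is to recover $(B,b)$ from the polynomial $\det(tI-B-sbb^T)$, as in the work of Farrugia~\cite{Farrugia}. For uniformly random zero--one $B$ and $b$, it was conjectured by Lvov and Van Werde in~\cite{LVW} that a certain squarefreeness condition, which is sufficient for recovery, holds with limiting probability $0.2943\ldots$. Theorem~\ref{thm:main}, averaged over the diagonal, shows that recovery itself succeeds with probability tending to one. It says nothing about squarefreeness.

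\subsection{Proof ideas}

A second solution of~\eqref{eq:walks} produces a rational orthogonal matrix, and from it a $B$-invariant subgroup $M$ of the integer lattice which contains $b$. The annihilator of $M$ is isotropic and contains a short nonzero vector. This starting point is standard~\cite{WX}. A local study of the denominators and Fourier analysis over finite rings are also ingredients of~\cite{Xiang}.

We show that the short vector forces $M$ to have large index. A first moment calculation excludes subgroups of intermediate index above $M$. The remaining possibility is that $b$ is orthogonal to an isotropic eigenvector of $B$ over a large finite field. The characteristic of that field divides the discriminant of $B$. As in the work of Nguyen and Wood~\cite{NW1,NW2}, this leaves polynomially many candidates, known before $b$ is exposed. We must then show that, simultaneously for all primes, no invariant subspace of large index is \emph{thick}, meaning that it carries a substantial part of the mass of a lazy random vector.

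For this step we use the method of Liang, Yu, and Yu in~\cite[Section~4]{LYY}. They bound the probability of a thick column space by fixing a few columns and comparing the remaining equations with those of one auxiliary matrix, built from a block with independent entries. The thick subspaces containing the auxiliary column space are then counted by sampling a few vectors.

In our setting neither the eigenvalue nor the prime is known, and there are too many of each for a union bound. We replace a thick invariant subgroup by a smaller one which can be rebuilt from a thick subspace and the fixed columns alone. The fixed columns then determine the action of $B$ on the quotient, so no eigenvalue has to be chosen. All very large primes are treated together with characteristic zero.

\subsection{Notation}

Write $[m]=\{1,\dots,m\}$, and let $e_j$ be the standard basis vectors. We identify $\Z^I$ with the vectors supported on $I$. Let $\T=\mathbb R/\Z$ and $\ee(\theta)=e^{2\pi i\theta}$. For $\theta\in\T$, let $\|\theta\|$ be its distance to $0$. For $u\in\T^m$, put $\|u\|^2=\sum_j\|u_j\|^2$.

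Let $\Gamma$ be a finitely generated abelian group. Its dual $\widehat\Gamma=\operatorname{Hom}(\Gamma,\T)$ carries the Haar probability measure. For $x\in\Z^m$ and $v\in\Gamma^m$, put $x\cdot v=\sum_jx_jv_j$. An integer matrix $Z$ with $m$ columns thus acts on $\Gamma^m$, with kernel $\ker_\Gamma Z$. Homomorphisms are applied to vectors coordinatewise.

The \emph{quotient vector} of a subgroup $M\le\Z^m$ is $v=(e_j+M)_{j\in[m]}\in\Gamma^m$, where $\Gamma=\Z^m/M$. The annihilator of $M$ is
\[
 M^\circ=\{u\in\T^m:x\cdot u=0\text{ for all }x\in M\}
 =\{\chi(v):\chi\in\widehat\Gamma\}.
\]
We put $\F_0=\Q$. If $\ell$ is zero or prime and $V\subseteq\F_\ell^m$ is a subspace, then $\widetilde V$ is the group of integer vectors whose image lies in $V$.

The letters $c,C$ denote positive absolute constants which may change from line to line. All asymptotic estimates are uniform in the other parameters.

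\subsection{Organization}

Section~\ref{sec:prelim} contains the estimates for random walks on groups. Section~\ref{sec:reduction} passes to invariant subgroups and states three propositions about them. The first two are proved in Section~\ref{sec:thick}. Section~\ref{sec:isotropic} proves the third and deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

From now on, $N$ is sufficiently large, $\mu=p(1-p)$, and $L$ satisfies
\begin{equation}\label{eq:range}
 (\log N)^{10}\le L^9\le2\mu N.
\end{equation}
We put
\[
 \tau=e^{-L},\qquad q=e^{L^2},\qquad k=\lceil2L/\mu\rceil,\qquad\delta=10^{-5}.
\]
We will often use the consequences
\[
 \log N=o(L),\qquad L^4/\mu=o(N),\qquad k=O(N/L^8).
\]

\subsection{Basic tools}

In any dimension, let $\sigma$ be the law of a vector with independent coordinates which equal $1$ and $-1$ with probability $\mu/2$ each, and $0$ otherwise. Define $\sigma_*$ in the same way with $\mu/4$ in place of $\mu/2$. For a subspace $V$, write $\sigma(V)=\sigma(\widetilde V)$, and similarly for $\sigma_*$.

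Let $\phi,\psi,\psi_*$ be the characteristic functions on $\T$ of a Bernoulli$(p)$ variable and of a coordinate under $\sigma$ and $\sigma_*$. Then
\[
 |\phi(\theta)|^2=1-4\mu\sin^2\pi\theta,\qquad
 \psi(\theta)=1-2\mu\sin^2\pi\theta,\qquad
 \psi_*(\theta)=1-\mu\sin^2\pi\theta.
\]
Consequently,
\begin{equation}\label{eq:char}
 |\phi|\le\psi\le\psi_*^2\le1,\qquad|\phi(\theta)|\le e^{-8\mu\|\theta\|^2}.
\end{equation}
For $v\in\Gamma^m$, let
\[
 \rho(v)=\sigma(\{x:x\cdot v=0\})=\int_{\widehat\Gamma}\prod_j\psi(\chi(v_j))\,d\chi,
\]
and define $\rho_*(v)$ using $\sigma_*$. The first lemma is a form of~\cite[Lemma~2.5]{LYY} for groups; see also~\cite{KKS,CJMS}.

\begin{lemma}[Comparison]\label{lem:comparison}
Let $\xi$ have $m$ independent Bernoulli$(p)$ coordinates. For all $v\in\Gamma^m$, $g\in\Gamma$, and $I\subseteq[m]$,
\[
 \Prob[\xi\cdot v=g]\le\rho(v)\le\rho(v_I).
\]
\end{lemma}

\begin{proof}
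By Fourier inversion, the probability is at most $\int\prod_j|\phi(\chi(v_j))|\,d\chi$. Both inequalities now follow from $|\phi|\le\psi\le1$.
\end{proof}

A set $K\subseteq[m]$ \emph{anchors} a subgroup $M\le\Z^m$ if for every $j\notin K$ there is $c_j\in\{0,\pm1\}^K$ with $e_j-c_j\in M$. This property is kept when $K$ or $M$ is enlarged.

\begin{lemma}[Anchors]\label{lem:anchor}
If $\sigma(M)\ge\tau/4$, then a set of at most $k$ indices anchors $M$.
\end{lemma}

\begin{proof}
Choose a maximal $K$ with $M\cap\{0,\pm1\}^K=\{0\}$. By maximality, $K$ anchors $M$. The quotient vector satisfies $e^{-2L}\le\rho(v)\le\rho(v_K)=(1-\mu)^{|K|}$, so $|K|\le k$.
\end{proof}

\begin{lemma}[Corank moments]\label{lem:corank}
Let $0\le s\le m\le N$. Let $Z$ have $m$ columns and $m-s$ independent rows, all with law $\sigma$ or all with law $\sigma_*$. Let $h$ be the codimension of its row space over a fixed field. For $a\ge\log N$,
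\[
 \E e^{ah}\le(N+1)\exp(as+2a^2/\mu).
\]
If $s\le1$ and $|\Gamma|\le q^2$, then $\E|\ker_\Gamma Z|^4=e^{o(N)}$.
\end{lemma}

\begin{proof}
In any field, the entries have atoms of size at most $1-\mu/2$. A vector in a subspace of codimension $j$ is determined by some fixed $m-j$ coordinates. So a row lies in such a subspace with probability at most $e^{-\mu j/2}$, as observed by Odlyzko~\cite{Odlyzko}. If $h=s+j$, then some $j$ rows lie in the span of the others, which has codimension at least $j$. Hence $\Prob[h=s+j]\le N^je^{-\mu j^2/2}$. The first bound follows from $2aj-\mu j^2/2\le2a^2/\mu$.

Let $h_\ell$ be the codimension over $\F_\ell$. Modulo any power of $\ell$, the quotient of $\Z^m$ by the rows has $h_\ell$ generators. Thus $|\ker_\Gamma Z|\le|\Gamma|^{\max h_\ell}$, the maximum being over the $O(L^2)$ primes dividing $|\Gamma|$. Apply the first bound with $a=8L^2$ for each of these primes.
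\end{proof}

\subsection{A comparison of two lazy walks}

Making a walk lazier increases its return probability by a constant factor, unless the walk is nearly uniform on a finite subgroup. Estimates of this kind go back to Hal\'asz~\cite{Halasz} and Kahn, Koml\'os, and Szemer\'edi~\cite{KKS}, and to Maples~\cite{Maples} for finite fields. We find the subgroup by a standard argument for sets of small doubling; compare Fournier~\cite{Fournier}.

\begin{lemma}[Gain or subgroup]\label{lem:gain}
Let $\kappa=(\delta/100)^2$ and $v\in\Gamma^m$. If $\rho(v)>(1-\kappa)\rho_*(v)$, then there is a finite subgroup $\Gamma_0\le\Gamma$ with
\[
 \rho(v)\le\frac{1.1}{|\Gamma_0|},\qquad
 |\{j:v_j\notin\Gamma_0\}|\le\frac{\delta}{4\mu}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=\delta/100$, $\rho_*=\rho_*(v)>0$, and $f(\chi)=\prod_j\psi_*(\chi(v_j))$. If $\eta$ has law $\sigma_*$, then
\[
 1-f(\chi)=\tfrac12\E|1-\ee(\chi(\eta\cdot v))|^2.
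\]
Hence $\sqrt{1-f}$ is subadditive. Let $X=\{f\ge1-\alpha\}$, a compact symmetric set containing $0$. On the $j$-fold sumset $jX$, we have $f\ge1-j^2\alpha$.

By~\eqref{eq:char}, $\int f^2\ge\rho(v)$, so $\int f(1-f)\le\alpha^2\rho_*$. The integral of $f$ outside $X$ is therefore at most $\alpha\rho_*$. Writing $|\cdot|$ for Haar measure, we get
\[
 |X|\ge(1-\alpha)\rho_*,\qquad|5X|\le\frac{\rho_*}{1-25\alpha}<2|X|.
\]
For $\chi\in4X$, the subsets $X$ and $\chi+X$ of $5X$ must meet, so $\chi\in2X$. Thus $2X$ is a closed subgroup of positive measure. Its annihilator $\Gamma_0$ has order $1/|2X|$. The first conclusion follows from $\rho(v)\le\rho_*\le|2X|/(1-\alpha)$.

On $2X$ we have $\mu\sum_j\sin^2\pi\chi(v_j)\le-\log f(\chi)\le8\alpha$. Each term with $v_j\notin\Gamma_0$ has mean $1/2$ over $2X$. There are therefore at most $16\alpha/\mu$ such terms.
\end{proof}

\section{Reduction to invariant subgroups}\label{sec:reduction}

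Let $B$ be an $N\times N$ matrix distributed as in Theorem~\ref{thm:main}. Let $b\in\{0,1\}^N$ have independent Bernoulli$(p)$ coordinates and be independent of $B$. We call $b$ \emph{cyclic} if $b,Bb,\dots,B^{N-1}b$ span $\Q^N$.

A subgroup $M\le\Z^N$ is \emph{invariant} if $BM\subseteq M$. Since $B$ is symmetric, this implies $BM^\circ\subseteq M^\circ$. It is \emph{thick} if $\sigma(M)\ge\tau$. A subgroup of finite index is \emph{spread} if
\[
 \|u\|^2\ge\delta N\quad\text{for every nonzero }u\in M^\circ.
\]
It is \emph{isotropic} if $M^\circ$ is contained in the image in $\T^N$ of a lattice $\Lambda\subseteq\Q^N$ on which all inner products are integers. Any subgroup containing an isotropic subgroup is isotropic.

\begin{lemma}[Subgroup of a second solution]\label{lem:reduction}
Suppose that $b$ is cyclic. Let $B'$ be a symmetric $N\times N$ integer matrix, and let $b'\in\Z^N$ satisfy
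\[
 b^TB^jb=(b')^T(B')^jb',\qquad0\le j\le2N-1.
\]
Then either some signed permutation matrix $O$ satisfies $B'=O^TBO$ and $Ob'=b$, or $b$ lies in an invariant isotropic subgroup which is not spread.
\end{lemma}

\begin{proof}
Let $W=(b,Bb,\dots,B^{N-1}b)$, and define $W'$ in the same way. We have $W^TW=(W')^TW'$ and $W^TBW=(W')^TB'W'$. Thus $W'$ is invertible, and $O=W(W')^{-1}$ is a rational orthogonal matrix with $B'=O^TBO$ and $Ob'=b$. If $O$ is integral, it is a signed permutation matrix.

Otherwise, let $\Lambda=O\Z^N$ and $M=\Lambda\cap\Z^N$. Then $M$ is invariant, has finite index, and contains $b$. The lattices $\Lambda$ and $\Z^N$ are self-dual, so $M^\circ=(\Lambda+\Z^N)/\Z^N$. Hence $M$ is isotropic. A nonintegral column of $O$ gives a nonzero $u\in M^\circ$ with $\|u\|\le1$.
\end{proof}

We exclude the second alternative using three propositions.

\begin{proposition}[Thick subgroup bound]\label{prop:thick}
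With probability at least $1-e^{-c\mu N}$, every thick invariant subgroup whose quotient is torsion-free or elementary abelian has index at most $q$.
\end{proposition}

\begin{proposition}[Small index]\label{prop:spread}
With probability at least $1-e^{-c\mu N}$, every invariant subgroup of index at most $q^2$ is spread.
\end{proposition}

\begin{proposition}[Intermediate index]\label{prop:middle}
The probability that $b$ lies in a spread invariant isotropic subgroup with index in $(q,q^2]$ is at most $Cq^{-1/2}$.
\end{proposition}

Before proving them, we apply Proposition~\ref{prop:thick} to maximal invariant subgroups. The treatment of repeated eigenvalues by deleting a vertex follows Tao and Vu~\cite{TV}.

\begin{lemma}[Large simple quotients]\label{lem:simple}
Suppose that also $L^9\le2\mu(N-2)$. With probability at least $1-4N^6\tau$, the vector $b$ is cyclic, and no maximal invariant subgroup of index greater than $q$ is isotropic and contains $b$.
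\end{lemma}

\begin{proof}
Let $f_B$ be the characteristic polynomial of $B$, and let $\Delta_B$ be its discriminant. Define a list $\mathcal L(B)$ of nonzero invariant subspaces as follows.
\begin{enumerate}
\item For each irreducible factor $g$ of $f_B$ over $\Q$, include $\ker g(B)\subseteq\Q^N$.
\item If $\Delta_B\ne0$, take each prime $\ell\mid\Delta_B$ and each irreducible factor $g$ of $f_B$ over $\F_\ell$ with $\ell^{\deg g}>q$. Include $\ker g(B)\subseteq\F_\ell^N$. If at most two of its minimal nonzero invariant subspaces are totally isotropic, include those as well.
\end{enumerate}
Since $|\Delta_B|\le(2N)^{N^2}$, the list has at most $N^4$ members. The integer vectors orthogonal to a member form an invariant subgroup of index greater than $q$, possibly infinite, with torsion-free or elementary abelian quotient. Call $(B,b)$ \emph{generic} if $b$ is orthogonal to no member of $\mathcal L(B)$. By Proposition~\ref{prop:thick} and Lemma~\ref{lem:comparison}, this fails with probability at most $e^{-c\mu N}+N^4\tau\le2N^4\tau$.

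Let $B^{(i)}$ be obtained by deleting row and column $i$, and let $b^{(i)}$ be column $i$ without its diagonal entry. The same bound applies to each pair $(B^{(i)},b^{(i)})$, and to the pairs obtained from $B^{(i)}$ by one more deletion. So with probability at least $1-4N^6\tau$, all these pairs are generic. We assume this from now on.

We use the following observation over $\Q$ or $\F_\ell$. Let $\lambda$ be an eigenvalue of $B$ with minimal polynomial $g$, and let $Y$ be its eigenspace over the algebraic closure. Suppose that $\dim Y\ge2$. Choose $i$ and $y\in Y$ with $y_i=1$. Then $Y'=\{w\in Y:w_i=0\}$ is a space of $\lambda$-eigenvectors of $B^{(i)}$, of dimension $\dim Y-1$. The equation $By=\lambda y$ shows that $b^{(i)}$ is in the image of $B^{(i)}-\lambda I$, and hence is orthogonal to its kernel. The polynomial $g$ is separable, so taking Galois conjugates gives
\begin{equation}\label{eq:deletion}
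 b^{(i)}\perp\ker g(B^{(i)})\ne\{0\}.
\end{equation}

Over $\Q$, this contradicts genericity. Thus $\Delta_B\ne0$, and in the same way $\Delta_{B^{(i)}}\ne0$ for all $i$. Every nonzero rational invariant subspace now contains a space $\ker g(B)$ from~(1). The orthogonal complement of the vectors $B^jb$ must therefore be zero, so $b$ is cyclic.

Suppose that $b$ lies in an isotropic maximal invariant subgroup $M$ of index greater than $q$. Then $\Z^N/M\cong\F_\ell[t]/(g)$ for a prime $\ell$ and an irreducible $g$. We can write $M^\circ=\ell^{-1}W$, where $W\subseteq\ker g(B)$ is a minimal nonzero invariant subspace of $\F_\ell^N$. It is orthogonal to $b$. Its elements have lifts in $\ell\Lambda$, with $\Lambda$ as in the definition of isotropy, so $W$ is totally isotropic.

An eigenvector $w$ with $w\cdot w=0$ forces a repeated root of the characteristic polynomial. Indeed, $w\in w^\perp$, and the matrix acts by the same scalar on $w$ and on the quotient by $w^\perp$. In particular, $\ell\mid\Delta_B$.

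Let $Y$ be the eigenspace of a root of $g$. If $\dim Y\ge3$, or if $\dim Y=2$ and $w\cdot w$ vanishes on $Y$, then $Y'$ contains a nonzero vector with $w\cdot w=0$. In that case $\ell\mid\Delta_{B^{(i)}}$, and~\eqref{eq:deletion} contradicts genericity. In the remaining cases, $Y$ has at most two isotropic lines. A minimal nonzero invariant subspace of $\ker g(B)$ is determined by the line in which it meets $Y$ after extension of scalars. Hence $W\in\mathcal L(B)$, again contradicting genericity.
\end{proof}

\section{Invariant subgroup bounds}\label{sec:thick}

In this section we prove Propositions~\ref{prop:thick} and~\ref{prop:spread}. We treat vectors of small support first, using $B$ itself. Every other estimate then gains a factor $e^{-cN}$, which absorbs losses of size $e^{o(N)}$.

\subsection{Vectors of small support}

Call the value $1$ \emph{rare} if $p\le1/2$, and call $0$ rare otherwise. Let $\mathcal G$ be the event that both of the following hold.
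\begin{enumerate}
\item Each column of $B$ has at most $4\mu N$ rare entries off the diagonal.
\item Every $u\in\T^N$ with $|\supp u|\le N/(\log N)^3$ satisfies $|\supp Bu|\ge2|\supp u|$.
\end{enumerate}

\begin{lemma}[Growth of supports]\label{lem:growth}
We have $\Prob[\mathcal G]\ge1-e^{-c\mu N}$.
\end{lemma}

\begin{proof}
Property (1) follows from Chernoff's inequality, since $\min\{p,1-p\}\le2\mu$.

For (2), fix sets $S,S'$ with $1\le s=|S|\le N/(\log N)^3$ and $|S'|=2s$. Expose one at a time the rows of $B$ indexed outside $S\cup S'$, restricted to $S$. They are independent Bernoulli vectors. If some $u$ has $\supp u=S$ and $\supp Bu\subseteq S'$, then the subgroup of $\Z^S$ generated by these rows contains no $e_j$.

Suppose that the subgroup generated so far contains no $e_j$. Its quotient vector $v$ has no zero coordinate. Take $I\subseteq S$ of size $\min\{s,\lfloor1/\mu\rfloor\}$. By Lemma~\ref{lem:comparison}, the next row lies in the subgroup with probability at most
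\[
 \rho(v_I)\le1-|I|\mu(1-\mu)^{|I|-1}\le1-c\min\{1,\mu s\}.
\]

Next consider the covolume of the subgroup in its real span, which is always at least $1$. A step which raises the rank multiplies it by at most $\sqrt s$. Any other step which enlarges the subgroup divides it by at least $2$. So at most $s+\frac s2\log_2s\le s\log N$ steps enlarge the subgroup, and at least $N/2$ steps do not. Summing over $S$, $S'$, and the positions of the enlarging steps gives the bound
\[
 \exp\bigl(Cs(\log N)^2-c\min\{N,\mu Ns\}\bigr).
\]
The first term in the exponent is $o(\min\{N,\mu Ns\})$. It remains to sum over $s$.
\end{proof}

\begin{lemma}[Removing few coordinates]\label{lem:index}
Suppose that $\mathcal G$ holds. Let $M$ be invariant, with quotient vector $v$. If a finite subgroup $\Gamma_1$ contains all but at most $N/(\log N)^3$ coordinates of $v$, then $M$ has index at most $|\Gamma_1|^{2\log N}$.
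\end{lemma}

\begin{proof}
Let $I=\{j:v_j\in\Gamma_1\}$ and $t=\lceil\log_2N\rceil$. The elements of $M^\circ$ have at most $|\Gamma_1|$ restrictions to $I$. The homomorphism $u\mapsto((B^ju)_I)_{0\le j\le t}$ is injective on $M^\circ$. Indeed, for a nonzero $u$ in its kernel, the supports of $u,Bu,\dots,B^tu$ would double at each step while staying outside $I$. Thus $|M^\circ|\le|\Gamma_1|^{t+1}$.
\end{proof}

\subsection{Counting through a common subspace}

Fix $\ell$, zero or prime, and $m\le N$. Put $\gamma=\tau/(4N)$, so that $\gamma\ge e^{-2L}$. A subspace $V\subseteq\F_\ell^m$ is a \emph{core} if $\sigma(V)\ge\tau/4$ and
\[
 \sigma(V)-\sigma(V')\ge\gamma\quad\text{for every proper subspace }V'\subset V.
\]
A core is spanned by the image of $X_V=\widetilde V\cap\{0,\pm1\}^m$, since this image spans a subspace of the same mass. Part (2) of the next lemma is our version of~\cite[Lemma~4.2]{LYY}.

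\begin{lemma}[Cores]\label{lem:core}
\leavevmode
\begin{enumerate}
\item Every subspace $U$ with $\sigma(U)\ge\tau/2$ contains a core of mass at least $\sigma(U)-\tau/4$.
\item If $T$ is a subspace of codimension $h$, then at most $2e^{2Lh}$ subspaces have the form $T+V$ with $V$ a core.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pass to a proper subspace as long as this can be done with a loss of mass less than $\gamma$. There are at most $N$ steps.

For (2), suppose that $\dim(T+V)=\dim T+s$, and sample independent vectors $\eta_1,\dots,\eta_s$ from $\sigma$. Let $T_j=T+\spn(\eta_1,\dots,\eta_j)$. If $T_j$ is a proper subspace of $T+V$, then $T_j\cap V$ is a proper subspace of $V$. So $\eta_{j+1}\in V\setminus T_j$ with conditional probability at least $\gamma$. It follows that $\Prob[T_s=T+V]\ge\gamma^s$. Since $T_s$ takes only one value, at most $\gamma^{-s}$ spaces can satisfy this inequality. Now sum over $0\le s\le h$.
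\end{proof}

A subgroup $M\le\Z^m$ is \emph{wide} if every subgroup of $\Z^m/M$ of order at most $5/\tau$ misses more than $1/\mu$ coordinates of the quotient vector. Every subgroup of a wide subgroup is wide.

\begin{lemma}[Independent rows]\label{lem:independent}
Let $N/3\le m\le N$, and let $Z$ be an $m\times m$ matrix with independent rows of law $\sigma$. The probability that its rows lie in a subspace $W\subseteq\F_\ell^m$ with $\sigma(W)\ge\tau/2$ and $\widetilde W$ wide is at most $e^{-cN}$.
\end{lemma}

\begin{proof}
Given such a $W$, choose a core $V\subseteq W$. By Lemma~\ref{lem:anchor}, it has codimension at most $k$. Hence some $k$ rows span a space $T$ for which $T+V$ contains every row. Since $T+V\subseteq W$, the group $\widetilde{T+V}$ is wide.

Fix the positions and the values of these $k$ rows. Let $\mathcal W$ be the family of spaces $U=T+V$ with $V$ a core and $\widetilde U$ wide. Each has mass at least $\tau/4$, so Lemma~\ref{lem:gain} gives $\sigma(U)\le(1-\kappa)\sigma_*(U)$. Let $T_*$ be the span of $m-k$ independent vectors of law $\sigma_*$. The probability that the other rows of $Z$ lie in a member of $\mathcal W$ is at most
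\[
 \sum_{U\in\mathcal W}\sigma(U)^{m-k}
 \le(1-\kappa)^{m-k}\,\E|\{U\in\mathcal W:T_*\subseteq U\}|.
\]
Every $U$ counted on the right has the form $(T+T_*)+V$. By Lemmas~\ref{lem:core} and~\ref{lem:corank}, the expectation is at most $\exp(CL^2/\mu)=e^{o(N)}$. The positions can be chosen in at most $N^k=e^{o(N)}$ ways.
\end{proof}

\subsection{Proof of the thick subgroup bound}

Put $\ell_0=N^{3k}=e^{o(N)}$. For a prime $\ell\le\ell_0$, say that $M\le\Z^N$ has \emph{type $\ell$} if $\ell\Z^N\subseteq M$. Say that $M$ has \emph{type $0$} if $\Z^N/M$ has no element of prime order at most $\ell_0$. Each type is closed under intersections. Every subgroup considered in Proposition~\ref{prop:thick} has a type, and all primes above $\ell_0$ fall under type $0$.

\begin{lemma}[Saturation]\label{lem:saturation}
Let $M$ have type $\ell$. Let $X\subseteq M$ be a set of vectors with entries in $[-N,N]$ and with $\sigma(X)\ge\tau/4$. If $U$ is the span of $X$ over $\F_\ell$, then $\widetilde U\subseteq M$.
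\end{lemma}

\begin{proof}
This is clear when $\ell$ is prime, so let $\ell=0$. By Lemma~\ref{lem:anchor}, a set $K$ of size at most $k$ anchors the group $\langle X\rangle$. Replacing each $e_j$ by $c_j$ for $j\notin K$ presents $\Z^N/\langle X\rangle$ as a quotient of $\Z^K$ by vectors with entries in $[-N^2,N^2]$. The order of its torsion subgroup $\widetilde U/\langle X\rangle$ divides a nonzero minor of these relations, so it is at most $(kN^2)^k\le\ell_0$. The image of this subgroup in $\Z^N/M$ is therefore trivial.
\end{proof}

Fix a type $\ell$ and a set $K\subseteq[N]$. For a subspace $V\subseteq\F_\ell^N$, let $\cl(V)$ be the smallest subgroup $M\supseteq\widetilde V$ of type $\ell$ such that
\[
 B(M\cap\Z^K)\subseteq M.
\]
The map $\cl$ is monotone. It depends on $B$ only through the matrix $F$ of columns indexed by $K$.

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
We consider sets $K$ with $|K|\in\{2k,2k+1\}$ and $N-|K|$ even. For each, fix a partition $[N]\setminus K=P\sqcup Q$ into equal parts. Let $\mathcal M=\mathcal M(\ell,K,F)$ be the finite family of subgroups $M'=\cl(V)$ such that
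\begin{enumerate}
\item $V$ is a core, $\sigma(V)\ge\tau/2$, and $K$ anchors $\widetilde V$;
\item $M'\cap\Z^P$ is wide in $\Z^P$, or $M'\cap\Z^Q$ is wide in $\Z^Q$.
\end{enumerate}

Suppose that $\mathcal G$ holds, and that $M$ is a thick invariant subgroup of type $\ell$ and index greater than $q$. We first show that, for some $K$, a member of $\mathcal M$ is invariant.

Apply Lemma~\ref{lem:saturation} to $M\cap\{0,\pm1\}^N$, and then apply Lemma~\ref{lem:core}. This gives a core $V$ with $\widetilde V\subseteq M$ and $\sigma(V)\ge\tau/2$. Let $K_0$ anchor $\widetilde V$, with $|K_0|\le k$, and put $y_j=e_j-c_j\in\widetilde V$ for $j\notin K_0$. As $\codim V\le k$, there is a set $J$ of at most $k$ indices such that
\[
 By_j\in V+\spn\{By_i:i\in J\}\quad\text{for all }j\notin K_0.
\]
Choose $K\supseteq K_0\cup J$ of the required size, and let $M'=\cl(V)$. Then $M'\subseteq M$.

For $i\in J$, the vector $y_i$ is supported on $K$, so $By_i\in M'$. Lemma~\ref{lem:saturation}, applied to $X_V\cup\{By_i:i\in J\}$, gives $By_j\in M'$ for every $j\notin K_0$. The group $M'$ is generated by the $y_j$ and by $M'\cap\Z^{K_0}$. Hence $M'$ is invariant.

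If neither $M\cap\Z^P$ nor $M\cap\Z^Q$ were wide, a group of order at most $25/\tau^2$ would contain all but at most $|K|+2/\mu$ coordinates of the quotient vector of $M$. Lemma~\ref{lem:index} would bound the index of $M$ by $(25/\tau^2)^{2\log N}\le q$. Thus one of them is wide. Since $M'\subseteq M$, we conclude that $M'\in\mathcal M$.

Now fix $\ell,K,F$. Let $Z$ be a $P\times Q$ matrix with independent rows of law $\sigma$. With the coordinates ordered as $K,P,Q$, put
\[
 H=\begin{pmatrix}0&0&0\\0&0&Z\\0&Z^T&0\end{pmatrix},
\]
and let $T$ be the column space of $H$ over $\F_\ell$.

Fix $M'=\cl(V)\in\mathcal M$, with quotient vector $v$, and choose $c_j\in\Z^K$ with $e_j-c_j\in M'$ for $j\notin K$. If $M'$ is invariant, then
\[
 (Be_j)\cdot v=(Fc_j)\cdot v,\qquad j\in P\cup Q.
\]
The right sides are fixed. After conditioning on $B_{P\times P}$ and $B_{Q\times Q}$, this is one equation in the group $(\Z^N/M')^{P\cup Q}$, linear in the independent entries of $B_{P\times Q}$. By Lemma~\ref{lem:comparison},
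\begin{equation}\label{eq:common}
 \Prob[BM'\subseteq M'\mid F]
 \le\Prob[Zv_Q=0,\ Z^Tv_P=0]=\Prob[H\Z^N\subseteq M'].
\end{equation}

Suppose that $H\Z^N\subseteq M'$. Lemma~\ref{lem:saturation}, applied to $X_V$ together with the columns of $H$, gives $\widetilde{T+V}\subseteq M'$. This has two consequences. First, $M'=\cl(T+V)$. So for a given $H$, at most $2e^{2L\codim T}$ members of $\mathcal M$ contain $H\Z^N$, by Lemma~\ref{lem:core}. Second, the spaces $(T+V)\cap\F_\ell^Q$ and $(T+V)\cap\F_\ell^P$ contain the rows of $Z$ and of $Z^T$, respectively. Both have mass at least $\tau/2$ by Lemma~\ref{lem:comparison}, and one of the corresponding subgroups is wide by~(2). Thus the event in Lemma~\ref{lem:independent} holds for $Z$ or for $Z^T$. Let $\mathcal E$ be the union of these two events.

Summing~\eqref{eq:common} and applying the Cauchy--Schwarz inequality, we obtain
\[
 \sum_{M'\in\mathcal M}\Prob[BM'\subseteq M'\mid F]
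 \le2\,\Prob[\mathcal E]^{1/2}\bigl(\E e^{4L\codim T}\bigr)^{1/2}
 \le e^{-cN}.
\]
The last step uses Lemmas~\ref{lem:independent} and~\ref{lem:corank}, and the fact that $\codim T$ is $|K|$ plus twice the corank of $Z$ over $\F_\ell$. Average over $F$, sum over the $e^{o(N)}$ choices of $\ell$ and $K$, and add the probability that $\mathcal G$ fails.
\end{proof}

\subsection{Subgroups of small index}

When the quotient is small, we can list all possible actions of $B$ on it. The same comparison then applies with no fixed columns.

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $|\Gamma|\le q^2$ and $m\in\{\lfloor N/2\rfloor,\lceil N/2\rceil\}$. Call $x\in\Gamma^m$ \emph{bad} if there are $\chi\in\widehat\Gamma$ and $\theta\in\T$, with $|\Gamma|\theta=0$, such that
\[
 \|\chi(x)-\theta\mathbf1\|^2\le2\delta N,\qquad|\supp\chi(x)|\ge\frac\delta{2\mu}.
\]
We claim that
\begin{equation}\label{eq:bad}
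 \sum_{x\text{ bad}}\rho(x)^{m-1}\le e^{-cN}.
\end{equation}
By Lemma~\ref{lem:corank}, the sum of $\rho_*(x)^{m-1}$ over $\Gamma^m$ is $e^{o(N)}$, since it is the expected size of a kernel. Hence the terms with $\rho(x)\le(1-\kappa)\rho_*(x)$ contribute at most $e^{-cN}$.

For any other bad $x$, take $\Gamma_0$ from Lemma~\ref{lem:gain}, and let $E=\{j:x_j\notin\Gamma_0\}$. Since $|E|<|\supp\chi(x)|$, the character $\chi$ is nonzero on $\Gamma_0$. There are $\exp(O(L^4+L^2/\mu))=e^{o(N)}$ choices for $\Gamma_0,E,x_E,\chi,\theta$. Fix them. An open arc of length $1/3$ contains at most half of any nontrivial finite subgroup of $\T$. So at most half of the elements $g\in\Gamma_0$ satisfy $\|\chi(g)-\theta\|<1/6$. All but at most $72\delta N$ coordinates of $x$ satisfy this inequality. The number of choices of $x$ is therefore at most
\[
 |\Gamma_0|^m\,2^{-m+|E|+72\delta N}\sum_{j\le72\delta N}\binom mj
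 \le(0.6|\Gamma_0|)^m.
\]
Each contributes at most $(1.1/|\Gamma_0|)^{m-1}$. This proves~\eqref{eq:bad}.

Fix a partition $[N]=P\sqcup Q$ with $|P|=\lfloor N/2\rfloor$. Suppose that $\mathcal G$ holds and that $M$ is invariant but not spread, with quotient $\Gamma$ and quotient vector $v$. We show that $v_P$ or $v_Q$ is bad. Take a nonzero $u\in M^\circ$ with $\|u\|^2<\delta N$. By property (2) of $\mathcal G$, there is a least $j\ge0$ for which $u'=B^ju$ has support of size at least $\delta/\mu$. If $j=0$, put $\theta=0$. If $j>0$, property (1) shows that $u'$ equals a constant $\theta$ outside at most $(4\mu N+1)\delta/\mu\le5\delta N$ coordinates. In both cases $|\Gamma|\theta=0$ and $\|u'-\theta\mathbf1\|^2\le2\delta N$. Since $u'\in M^\circ$, and one of $P,Q$ contains at least half of its support, the assertion follows.

Invariance gives $Bv=\Theta(v)$, where $\Theta\in\End\Gamma$ is induced by $B$. There are $\exp(O(L^4))=e^{o(N)}$ choices of $\Gamma$ and $\Theta$. Fix them, and let $Z$ be a $P\times Q$ matrix with independent rows of law $\sigma$. As in~\eqref{eq:common},
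\[
 \Prob[Bv=\Theta(v)]\le\Prob[Zv_Q=0,\ Z^Tv_P=0].
\]
Let $\mathcal E$ be the event that $\ker_\Gamma Z$ or $\ker_\Gamma Z^T$ contains a bad vector. The sum of the right side over all $v$ with $v_P$ or $v_Q$ bad is at most
\[
 \E\bigl[\mathbf1_{\mathcal E}\,|\ker_\Gamma Z|\,|\ker_\Gamma Z^T|\bigr].
\]
Each of $Z,Z^T$ has at least $m-1$ rows, where $m$ is its number of columns. So $\Prob[\mathcal E]\le2e^{-cN}$ by~\eqref{eq:bad}. H\"older's inequality and Lemma~\ref{lem:corank} bound the expectation by $e^{-cN}$. Summing over $\Gamma,\Theta$ and using Lemma~\ref{lem:growth} finishes the proof.
\end{proof}

\section{Isotropic subgroups and completion of the proof}\label{sec:isotropic}

The saving in Proposition~\ref{prop:middle} is only a power of the index, so we can no longer lose factors $e^{o(N)}$. We need a sharp estimate for spread subgroups. For a finite abelian group $\Gamma=\bigoplus_a\Z/d_a\Z$, with all $d_a\ge2$, put
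\[
 \omega(\Gamma)=\prod_{a<a'}\gcd(d_a,d_{a'}),\qquad
 \Gamma[2]=\{g\in\Gamma:2g=0\}.
\]

\subsection{An equidistribution bound}

The following lemma is a version, for growing groups and sparse matrices, of the estimate for codes obtained by Wood in~\cite[Section~4]{Wood}.

\begin{lemma}[Equidistribution]\label{lem:equidistribution}
Let $M$ be a fixed spread subgroup with quotient $\Gamma$ and quotient vector $v$, where $|\Gamma|\le q^2$. For every $w\in\Gamma^N$,
\[
 \Prob[Bv=w]\le2\,\omega(\Gamma)\,|\Gamma[2]|\,|\Gamma|^{-N}.
\]
\end{lemma}

\begin{proof}
Let $U$ range over the $N\times N$ matrices over $\T$ with all rows in $M^\circ$. Put $X=U+U^T$ and $D(U)=\sum_{i\ne j}\|X_{ij}\|^2$. Fourier inversion on $\Gamma^N$ and~\eqref{eq:char} give
\begin{equation}\label{eq:fourier}
 \Prob[Bv=w]\le|\Gamma|^{-N}\sum_U\prod_{i<j}|\phi(X_{ij})|
 \le|\Gamma|^{-N}\sum_Ue^{-4\mu D(U)}.
\end{equation}

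Let $r=\lceil L^2/\delta^2\rceil$. For each $U$ there is a set $R$ of $r$ indices such that
\begin{equation}\label{eq:sample}
 \|u_R\|^2\ge\frac{\delta r}2\quad(0\ne u\in M^\circ),\qquad
 \sum_{j\in R}\sum_{i\ne j}\|X_{ij}\|^2\le\frac{2rD(U)}N.
\end{equation}
To see this, choose $r$ indices independently and uniformly. They are distinct with probability $1-o(1)$. The first condition fails with probability at most $|\Gamma|e^{-8\delta^2r}=o(1)$ by Hoeffding's inequality. The second fails with probability at most $1/2$ by Markov's inequality.

We first show that $D(U)\le\delta N/(10r^2)$ implies $X=0$. By~\eqref{eq:sample}, every nontrivial Fourier coefficient of a uniformly random subset sum of $v_R$ has modulus at most $e^{-\delta r}<1/|\Gamma|$. Hence each $g\in\Gamma$ equals $z(g)\cdot v$ for some $z(g)\in\{0,1\}^R$, and we take $z(0)=0$. The vectors
\[
 x=z(g)+e_j-z(g+v_j),\qquad g\in\Gamma,\ j\in[N],
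\]
lie in $M$. They generate $M$, because modulo them every integer vector is congruent to some $z(g)$. For such an $x$ we have $Ux=0$, so $Xx=U^Tx\in M^\circ$. By the triangle inequality,
\[
 \|Xx\|^2\le(2r+1)^2\bigl(D(U)+\tfrac14\bigr)<\delta N.
\]
Since $M$ is spread, $U^Tx=0$. Thus the columns of $U$ also lie in $M^\circ$, and so do the columns of $X$. The latter have squared norm less than $\delta N$, and hence vanish.

It follows that $U_{ij}=\beta(v_i,v_j)$ for a biadditive map $\beta:\Gamma\times\Gamma\to\T$ with $\beta(g,g')=-\beta(g',g)$. There are $\omega(\Gamma)|\Gamma[2]|$ such maps. It remains to show that the other matrices contribute at most $1$ to the last sum in~\eqref{eq:fourier}.

Consider those with $\lceil D(U)/N\rceil=s\ge1$. Call $i\notin R$ \emph{heavy} if $\sum_{j\in R}\|X_{ij}\|^2\ge\delta r/8$. By~\eqref{eq:sample}, there are at most $16s/\delta$ heavy indices. Given the rows of $U$ indexed by $R$, a row outside $R$ which is not heavy has only one possible value. Indeed, two values would differ by an element $u\in M^\circ$ with $\|u_R\|^2<\delta r/2$. The number of matrices under consideration is therefore at most
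\[
 (2N|\Gamma|)^{r+16s/\delta}\le e^{CsL^4}.
\]
Each has $D(U)\ge\max\{(s-1)N,\delta N/(10r^2)\}\ge csN/L^4$. By~\eqref{eq:range}, its weight is at most $e^{-csL^5}$. The sum over $s\ge1$ is $o(1)$.
\end{proof}

\subsection{Subgroups of intermediate index}

\begin{proof}[Proof of Proposition~\ref{prop:middle}]
Fix $\Gamma=\bigoplus_a\Z/d_a\Z$ of order at most $q^2$. Define
\[
 \Sigma=\bigoplus_{a\le a'}\Z/\gcd(d_a,d_{a'})\Z,\qquad
 \Phi:\Gamma\to\Sigma,\quad\Phi(g)=(g_ag_{a'})_{a\le a'}.
\]
Then $|\Sigma|=\omega(\Gamma)|\Gamma|=e^{o(N)}$, and $\Phi(\Gamma)$ generates $\Sigma$.

Suppose that $M$ is isotropic, and let $v\in\Gamma^N$ be its quotient vector under some identification $\Z^N/M\cong\Gamma$. The $a$-th component of $v$, divided by $d_a$, belongs to $M^\circ$. So this component has an integer lift in $d_a\Lambda$, with $\Lambda$ as in the definition of isotropy. The inner product of two such lifts is divisible by $d_ad_{a'}$. Hence
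\begin{equation}\label{eq:isotropy}
 \sum_{j=1}^N\Phi(v_j)=0.
\end{equation}

We count the solutions of~\eqref{eq:isotropy}. Let $\chi$ be a nonzero character of $\Sigma$, and put $f=\chi\circ\Phi$. The function $f$ is not identically zero, and $\beta(g,g')=f(g+g')-f(g)-f(g')$ is biadditive. For independent uniform $g,g'\in\Gamma$,
\[
 |\E_g\ee(f(g))|^2=\E_{g'}\bigl[\ee(f(g'))\,\E_g\ee(\beta(g,g'))\bigr].
\]
If $\beta\ne0$, the inner mean vanishes outside a proper subgroup, so this is at most $1/2$. If $\beta=0$, then $f$ is a nonzero character and the mean is zero. By Fourier inversion, the proportion of $v\in\Gamma^N$ satisfying~\eqref{eq:isotropy} is at most $|\Sigma|^{-1}+2^{-N/2}\le2/|\Sigma|$.

If $M$ is spread, then~\eqref{eq:char} also gives
\[
 \Prob[b\in M]\le|\Gamma|^{-1}+e^{-8\delta\mu N}\le2/|\Gamma|.
\]
Each subgroup with quotient isomorphic to $\Gamma$ gives $|\Aut\Gamma|$ vectors $v$. If it is invariant, each of them satisfies $Bv=\Theta(v)$ for some $\Theta\in\End\Gamma$. By Lemma~\ref{lem:equidistribution} and the independence of $b$ and $B$, the expected number of spread invariant isotropic subgroups which contain $b$ and have quotient $\Gamma$ is at most
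\[
 \frac{|\End\Gamma|}{|\Aut\Gamma|}\cdot
 \frac{2|\Gamma|^N}{\omega(\Gamma)|\Gamma|}\cdot
 \frac{2\omega(\Gamma)|\Gamma[2]|}{|\Gamma|^N}\cdot\frac2{|\Gamma|}
 =8\,\frac{|\End\Gamma|}{|\Aut\Gamma|}\,\frac{|\Gamma[2]|}{|\Gamma|^2}.
\]

If $\Gamma$ has $m_{\ell,e}$ cyclic summands of order $\ell^e$, then
\[
 \frac{|\Aut\Gamma|}{|\End\Gamma|}=\prod_{\ell,e}\prod_{j=1}^{m_{\ell,e}}(1-\ell^{-j});
\]
see~\cite{HR}. This is at least $4^{-\nu}$, where $\nu$ is the number of nonzero $m_{\ell,e}$. Since $\nu!\le|\Gamma|$, we have $4^\nu\le C|\Gamma|^{1/6}$. Splitting each group into its odd part and its $2$-part, we bound the sum over $q<|\Gamma|\le q^2$ by
\[
 Cq^{-1/2}\sum_\Gamma\frac{|\Gamma[2]|}{|\Gamma|^{4/3}}
 \le Cq^{-1/2}\sum_{|\Gamma|\text{ odd}}|\Gamma|^{-4/3}
 \sum_{\Gamma\text{ a }2\text{-group}}|\Gamma|^{-1/3}.
\]
Both series converge, since there are $x^{o(1)}$ abelian groups of order $x$.
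\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N=n-1$ and $L=d^{1/9}$. Then~\eqref{eq:range} and the hypothesis of Lemma~\ref{lem:simple} hold. Fix $i$, move it to the first position, and write
\[
 A=\begin{pmatrix}a&b^T\\b&B\end{pmatrix}.
\]
Outside an event of probability at most $5N^6\tau$, the conclusions of Proposition~\ref{prop:spread} and Lemma~\ref{lem:simple} hold, and the event in Proposition~\ref{prop:middle} does not. Assume this.

Let $A',i'$ satisfy~\eqref{eq:walks}, and define $a',b',B'$ in the same way. The Schur complement formula gives the identity of formal power series
\[
 \sum_{j\ge0}(A^j)_{ii}z^j=\Bigl(1-az-\sum_{j\ge0}b^TB^jb\,z^{j+2}\Bigr)^{-1}.
\]
Hence $a=a'$, and $b^TB^jb=(b')^T(B')^jb'$ for $0\le j\le2n-3=2N-1$. We may therefore apply Lemma~\ref{lem:reduction}. In its first alternative, the matrix $\operatorname{diag}(1,O)$ gives the required signed permutation.

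In the second alternative, $b$ lies in an invariant isotropic subgroup $M$ which is not spread. By Proposition~\ref{prop:spread}, its index exceeds $q^2$. Regard $\Z^N/M$ as a $\Z[t]$-module, with $t$ acting as $B$. A finite module over a commutative ring is the direct sum of its localizations, so each of its composition factors is also a quotient. Every subgroup containing $M$ is isotropic and contains $b$. Lemma~\ref{lem:simple} thus shows that all composition factors have order at most $q$.

A composition series now contains an invariant subgroup $M'\supseteq M$ with index in $(q,q^2]$. It is isotropic, contains $b$, and is spread by Proposition~\ref{prop:spread}. This is the event in Proposition~\ref{prop:middle}, which we have excluded.

A union bound over $i$ bounds the failure probability by $5n^7e^{-L}$. This is at most $e^{-L/2}$ for large $n$.
\end{proof}

\end{document}
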